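\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The minimal period conjecture for Newtonian systems]{A counterexample to the Rabinowitz minimal period conjecture for Newtonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

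\begin{abstract}
We disprove the minimal period conjecture of Rabinowitz for second order systems $\ddot q(t)=-\nabla U(q(t))$. For every $T>0$ and $n\geq 250$ we construct a smooth superquadratic potential on $\bR^n$, whose only critical point is a totally degenerate minimum, for which no solution has minimal period $T$. The proof slides each solution of minimal period $T$ along a surface until it is absorbed by a solution of period $T/2$.
\end{abstract}

\maketitle

\section{Introduction}

The study of periodic solutions of a Newtonian system
\begin{equation}\label{sys}
\ddot q(t)=-\nabla U(q(t)),\qquad q(t)\in\bR^n,
\end{equation}
around a minimum of the potential has two parts. One has to find the solutions, and one has to determine their minimal periods. The Liapunov center theorem does both: each non-resonant eigenvalue $\beta^2>0$ of the Hessian at a non-degenerate equilibrium gives solutions whose minimal periods tend to $2\pi/\beta$. P\'erez-Chavela, Rybicki and Strzelecki \cite{PRS} extended this to isolated, possibly degenerate, orbits of minima of a symmetric potential; see \cite{GKRS,S} for later developments. In these results the period is read off from a positive eigenvalue of the Hessian.

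If the Hessian vanishes, no period is distinguished, and one expects all of them to occur. In 1978 Rabinowitz \cite{R} considered potentials such that
\begin{enumerate}
\item[(U.1)] $U\geq0$, and $U(q)=o(|q|^2)$ as $q\to0$,
\item[(U.2)] there are $\mu>2$ and $r_0>0$ such that $0<\mu U(q)\leq\nabla U(q)\cdot q$ for $|q|\geq r_0$.
\end{enumerate}
He proved that \eqref{sys} has a non-constant $T$-periodic solution for every $T>0$, and conjectured that there is one with \emph{minimal} period $T$. He posed the same problem for first order Hamiltonian systems, which we do not discuss.

Under convexity assumptions the problem was solved by Ambrosetti and Mancini \cite{AM} and by Ekeland and Hofer \cite{EH}. Without convexity, Long obtained a $T$-periodic solution of \eqref{sys} with minimal period at least $T/(n+1)$, see \cite[Chapter 13]{L}. For even potentials the conjecture was proved by Fei, Kim and Wang \cite{FKW} when the Hessian is non-negative, and recently by Duan and Wu \cite{DW} without this assumption. We show that in general it is false.

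\begin{Theorem}\label{main}
Let $n\geq250$ and $T>0$. There is a potential $U\in C^\infty(\bR^n,\bR)$ such that
\begin{enumerate}
\item $U$ is a positive multiple of $|q|^4$ near $0$, and $U>0$, $\nabla U\neq0$ on $\bR^n\setminus\{0\}$,
\item $U$ satisfies {\rm(U.2)} with $\mu=2.01$,
\item system \eqref{sys} has no periodic solution with minimal period $T$.
\end{enumerate}
\end{Theorem}

The bound on $n$ comes from Nash's embedding theorem, and we have not tried to lower it.

We start with an almost radial potential and remove its infinitely many solutions of minimal period $T$ one at a time. Given such a solution, we build a M\"obius band bounded by it. The band is filled by loops of equal action, which would be solutions if a force normal to the band were supplied. One coordinate $z$ is constant on each loop. We supply the missing force by changing $U$ very close to the band, keeping $\partial_zU\geq0$ there. Then $\dot z$ is monotone near the band, and this prevents the birth of other periodic solutions. A last perturbation destroys all the loops except the core of the band, which has period $T/2$.

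Several ingredients are borrowed. The merging of critical points along an arc goes back to Takens \cite{Ta}. A degenerate periodic orbit guarded by a monotone coordinate is the mechanism of Wilson's plug \cite{W}; see \cite{C} for a Hamiltonian version. The role of period doubling in the continuation of periodic orbits was analysed by Mallet-Paret and Yorke \cite{MY}. Nash's theorem \cite{N} was used to prescribe Newtonian dynamics by Tao \cite{T}. We also use the non-crossing rule of von Neumann and Wigner \cite{NW} and a discrete form of Yorke's lower bound for periods \cite{Y}.

Section \ref{prelim} collects perturbation lemmas. In Section \ref{results} we construct the bands, prove the removal result (Proposition \ref{removal}), and apply it at low and then at high energies. In Section \ref{appl} we give an application to non-degenerate minima.

\section{Preliminary results}\label{prelim}

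Multiplying $U$ by a constant rescales time, so we take $T=2\pi$. All functions are smooth, and a bar denotes the mean over $t\in[0,2\pi]$.

An \emph{orbit} is a $2\pi$-periodic solution of \eqref{sys}, possibly constant, considered up to shift and reversal of time. It is \emph{primitive} if its minimal period is $2\pi$. A non-constant orbit is a \emph{rotation} if its velocity never vanishes. Otherwise it is a \emph{brake orbit}, and after a shift it is even in $t$. Along an orbit $q$ put
\[
\cL\xi=\ddot\xi+\nabla^2U(q)\xi,\qquad \cI(\xi)=\int_0^{2\pi}\bigl(|\dot\xi|^2-\nabla^2U(q)\xi\cdot\xi\bigr)\,dt .
\]
Solutions of $\cL\xi=0$ are \emph{Jacobi fields}. The orbit is \emph{non-degenerate} if all $2\pi$-periodic Jacobi fields are multiples of $\dot q$. Its \emph{index} is the Morse index of $\cI$. In the \emph{even setting} we consider only orbits and fields which are even in $t$, and these notions are understood accordingly.

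\subsection{Generic potentials}

Part (a) of the next lemma is a fixed period version of known results for fixed energy, see \cite{Ra} and the references there.

\begin{Lemma}\label{generic}
Let $\cO\subset\bR^m$ be open, $m\geq2$. There is a function $P$, vanishing outside $\cO$ and arbitrarily small in $C^2$, such that $U+P$ has the following properties.
\begin{enumerate}
\item[(a)] No trajectory contains a straight segment in $\cO$, and all orbits meeting $\cO$ are non-degenerate.
\item[(b)] If $m\geq6$ and $\cZ\subset\bR^{2m}$ is a given finite union of submanifolds of dimension at most $4$, then no non-constant arc of a solution with initial and final states in $\cZ$ meets $\cO$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We take $P$ in the Banach space of $\ell^1$-combinations of a suitably normalized sequence with dense span in $C_c^\infty(\cO)$, and show that both properties are generic.

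(a) On a straight trajectory with direction $e$, the vectors $(e\cdot\nabla)^j\nabla(U+P)$, $0\le j\le 3$, are parallel to $e$. These are $4(m-1)$ conditions on $2m-1$ parameters, so transversality excludes them. It also makes the constant orbits non-degenerate.

Regard rotations of minimal period $2\pi/k$ as elements of the space of $2\pi/k$-periodic loops, and brake orbits as elements of its even subspace. Such an orbit $q$ has an arc in $\cO$ which is covered once per period, respectively half-period. Suppose that a Jacobi field $\xi$ in this space satisfies $\int\nabla P_1(q)\cdot\xi\,dt=0$ for all $P_1$ supported near the arc. Then $\xi$ is a constant multiple of $\dot q$ on the arc, hence everywhere. By the Sard--Smale theorem, for generic $P$ the orbits are non-degenerate in their own spaces. Orbits with this property lie on countably many smooth branches $q(P)$.

Fix a branch and a curved arc of $q(P)$ in $\cO$. Let $\Theta\geq0$ be the squared distance to this arc times a cut-off. Adding $c\Theta$ to $P$ does not change the orbit. A Jacobi field tangent to a curved arc is a constant multiple of $\dot q$, so $\int\nabla^2\Theta\,\xi\cdot\xi\,dt$ is definite on $\ker\cL/\bR\dot q$. Hence the orbit is non-degenerate for small $c\neq0$, and non-degeneracy is open and dense along the branch.

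(b) By cutting the arc we may assume that its velocity has no interior zero, that it covers at most one period, and that it ends in $\cZ$ or with zero velocity. Then it has a simple point in $\cO$. Take a Jacobi field which does not vary the energy and cut it off just before this point. The force needed for this does no total work, so it is produced by a variation of $P$. Thus the final state can be varied in all $2m-1$ directions of the energy level. The arcs starting in $\cZ$ depend on $5$ parameters. Since $5+4<2m-1$ and $5<m$, transversality applies.
\end{proof}

An orbit without straight segments shares no arc with another orbit, because the curvature determines the speed. We call a closed set \emph{thin} if it is contained in a countable union of smooth images of $\bR^2$.

\begin{Lemma}\label{push}
Write $q=(x,y)$ with $y\in\bR^3$. Let $\gamma\subset\{y=0\}$ be a non-degenerate primitive orbit without straight segments, and let $\partial_yU=0$ on $\{y=0\}$ near $\gamma$. Let $K$ be thin, with $\gamma^{-1}(K)$ nowhere dense. Then there are arbitrarily $C^\infty$-small perturbations of $U$, supported in a fixed compact set close to $\gamma$ and disjoint from $K$, after which the continuation of $\gamma$ is embedded and misses $K$.
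\end{Lemma}

\begin{proof}
Cover $\gamma^{-1}(K)$ and the times of self-intersection by finitely many disjoint short intervals. (For a brake orbit we use $\cos t$ as the parameter and also cover its end points.) Choose a periodic $3\times3$ matrix function $Y(t)$ which on these intervals solves the $y$-part of the Jacobi equation and is close to distinct positive multiples of the identity. Extend $-\cL Y$ from $\gamma$ to a matrix function $p(x)$. For small $a\in\bR^3$ add to $U$ the function $y\cdot p(x)a$, times a cut-off which is radial in the coordinates vanishing on $\gamma$.

The continued orbit is $\gamma_a=\gamma+(0,Ya)+O(|a|^2)$. It is embedded for $a\neq0$. On our intervals the map $(t,a)\mapsto\gamma_a(t)$ is an immersion, so the set of $a$ for which $\gamma_a$ meets $K$ has measure zero.
\end{proof}

\subsection{Local perturbations}

\begin{Lemma}\label{persist}
Let orbits $q_j$ of $U+W_j$ converge to a non-degenerate, non-primitive orbit $q$ of $U$. Assume either that $W_j\to0$ in $C^2_{loc}$, or that $q$ is non-constant and the $W_j$ are bounded in $C^2$ and supported in balls shrinking to a point. Then $q_j$ is non-degenerate and non-primitive for large $j$. Under the first assumption this also holds in the even setting.
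\end{Lemma}

\begin{proof}
Let $q$ have period $2\pi/k$, $k\geq2$. In the first case, apply the implicit function theorem to $2\pi/k$-periodic and to $2\pi$-periodic loops, and use uniqueness. In the second case $q_j$ spends time $o(1)$ in the support of $W_j$. So the coefficients of the Jacobi equations converge in $L^1$, which gives non-degeneracy. If the differences $q_j(\cdot+2\pi/k)-q_j$ were non-zero, after normalization they would converge to a non-zero Jacobi field whose $k$ translates sum to zero. Such a field is not a multiple of $\dot q$.
\end{proof}

\begin{Lemma}\label{log}
Let $U_\tau$, $\tau\in[0,1]$, be potentials with the same $1$-jet along an embedded orbit $\gamma$, which is non-degenerate for all $\tau$. Let $d$ be a regularized distance to $\gamma$. Put $\widehat U=U_{\tau(\log d)}$, where $\tau(\cdot)$ vanishes for $d\geq\ve$, equals $1$ near $d=0$, and $|\tau'|\leq\ve$. Then $\widehat U\to U_0$ in $C^1$ as $\ve\to0$, and for small $\ve$ the only orbit of $\widehat U$ in a fixed neighborhood of the loop $\gamma$ is $\gamma$. The same holds in the even setting.
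\end{Lemma}

\begin{proof}
We have $\partial_\tau U_\tau=O(d^2)$, which gives the first claim. Suppose that there are orbits $q$ with $q-\gamma\perp\dot\gamma$ in $L^2$ and $0<\rho=\|q-\gamma\|_\infty\to0$ as $\ve\to0$. Along $q$,
\[
\nabla\widehat U-\nabla U_{\tau(\log\rho)}=O\bigl(\ve d\,(1+|\log(d/\rho)|)\bigr)=O(\ve\rho).
\]
Hence $(q-\gamma)/\rho$ subconverges to a non-zero Jacobi field of some $U_\tau$ orthogonal to $\dot\gamma$, a contradiction.
\end{proof}

Let now $\Psi_a$, with $a$ in an open subset of $\bR^2$, be a non-degenerate manifold of orbits of a potential $\tU$. That is, $\partial_{a_1}\Psi_a$, $\partial_{a_2}\Psi_a$ and $\dot\Psi_a$ form a basis of $\ker\cL$, the last field being omitted in the even setting. For fixed $P$ and small $\lambda\ne0$, the Liapunov--Schmidt reduction identifies the orbits of $\tU+\lambda P$ near a compact part of the family with the critical points of a function $C^2$-close to $a\mapsto\overline{P(\Psi_a)}$. The reduction respects non-degeneracy and shifts of time. We also need an exact version.

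\begin{Lemma}\label{slow}
Let $a(q)$ be a smooth map with $a(\Psi_a(t))=a$. If $F$ is small enough in $C^2$ near $a_0$, then the orbits of $\tU+F(a(q))$ near $\Psi_{a_0}$ are exactly the $\Psi_a$ with $dF(a)=0$.
\end{Lemma}

\begin{proof}
After a shift, write an orbit as $\Psi_a+\xi$ with $\xi\perp\ker\cL$. The equation gives $\|\xi\|\leq C|dF(a)|$. Pairing it with $\partial_a\Psi_a$ gives $|dF(a)|\leq C(\|F\|_{C^2}+\|\xi\|)\|\xi\|$. Hence $dF(a)=0$ and $\xi=0$. The converse is clear.
\end{proof}

\section{Main result}\label{results}

\subsection{Guides and bands}

Let $\gamma$ be an embedded, non-degenerate, primitive orbit which is not contained in a line. \emph{In this subsection and the next, if $\gamma$ is a brake orbit we work in the even setting.}

Write $q=(x,z,w)$, where $z\in\bR$ and $w\in\bR^{117}$. We call $(x,w)$ the horizontal coordinates and denote horizontal projection by a prime. We assume the following near all the loops considered below.
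\begin{enumerate}
\item[(S)] $U$ is a smooth function of $x$, $z$, $|w|^2$ and $Dw\cdot w$, for some diagonal matrix $D$, and $\partial_zU/z$ is smooth and positive. The orbit $\gamma$ lies in $\{z=0,\ w=0\}$, and $\partial_w^2U>0$ along it.
\end{enumerate}
Constant fields show that the index of $\gamma$ is at least $118$.

Divide the coordinates of $w$ into $39$ triples. In each triple choose an arc on which both quadratic forms are constant. The product of these arcs, scaled to lie in the unit sphere, is a flat $39$-dimensional manifold $\Sigma$. The value $U(x,z,\chi u)$ does not depend on $u\in\Sigma$.

Let $A$ be the mean of $\frac12|\dot\gamma|^2-U(\gamma)$. For a loop $X$ put
\[
E[X]=A+2\,\overline{U(X)},\qquad \alpha[X]=2\bigl(E[X]-U(X)\bigr)-|\dot X|^2 .
\]
Thus $\alpha/2$ is the kinetic energy which $X$ lacks in order to have constant energy and mean action $A$. In particular $\alpha[\gamma]=0$.

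\begin{Definition}
A \emph{guide} for $\gamma$ is a smooth family of loops $X(t,s)$, with $s$ in a closed interval slightly larger than $[-1,1]$, satisfying the following conditions.
\begin{enumerate}
\item[(G.1)] $X(t,1)=\gamma(t)$ and $X(t,-s)=X(t+\pi,s)$. Near $s=0$ the loops are $\pi$-periodic.
\item[(G.2)] The last components of $X$ are $z(s)$ and $\chi(s)u_0$, where $u_0\in\Sigma$. The functions $z$ and $\chi$ are positive on $(-1,1)$ and have simple zeros at $\pm1$. The field $\xi=-X_s(\cdot,1)$ is orthogonal to the linear span of $\gamma$.
\item[(G.3)] The function $\alpha=\alpha[X(\cdot,s)]$ lies between two positive multiples of $\chi^2$ if $\gamma$ is a rotation, and of $\chi^2\sin^2t\,(\cos^2t+s^2)$ if $\gamma$ is a brake orbit.
\item[(G.4)] $\alpha=(1-s)^2\,\xi\cdot\cL\xi+O(|1-s|^3)$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{tip}
The differential of $\alpha$ at $\gamma$ maps onto the functions of mean zero. For each $\xi$ orthogonal to the span of $\gamma$ there is $\xi_2$ with $\alpha[\gamma+\tau\xi+\tau^2\xi_2]=\tau^2\xi\cdot\cL\xi+O(\tau^3)$. If $\gamma$ is a rotation, a family which satisfies {\rm(G.1)--(G.3)} and $\xi\cdot\cL\xi>0$ can be made a guide by an arbitrarily $C^2$-small change of its loops.
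\end{Lemma}

\begin{proof}
The mean of $\alpha[X]/2$ is $A$ minus the mean action of $X$. Hence $d\alpha(\eta)$ has mean zero, and a computation shows that its time derivative is $-2\dot\gamma\cdot\cL\eta$. To obtain $d\alpha(\eta)=e$, solve $\cL\eta=-\frac12\dot e\,\dot\gamma/|\dot\gamma|^2$. The right side is smooth and $L^2$-orthogonal to $\dot\gamma$, so this is possible.

We have $d\alpha(\xi)=0$, and the coefficient of $\tau^2$ has the same mean as $\xi\cdot\cL\xi$. This gives the second claim. For the third, add to $X$ the required term of order $(1-s)^2$, cut off close to $s=1$. The leading coefficient of $\alpha$ becomes a convex combination of two positive functions.
\end{proof}

\begin{Lemma}\label{band}
Given a guide $X$, there is an arbitrarily $C^0$-close family
\[
\Psi(t,s)=X(t,s)+\chi(s)\bigl(u(t,s)-u_0\bigr),\qquad u(t,s)=u(t+\pi,-s)\in\Sigma,
\]
whose image $B$ has the following properties.
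\begin{enumerate}
\item[(B.1)] Near $B$ there is a potential $\tU$, independent of $z$ and equal to $U$ on $B$, for which all the loops $\Psi(\cdot,s)$ are orbits.
\item[(B.2)] $B$ and $B'$ are embedded surfaces with boundary, except for one cone point $\Psi(\pi/2,0)$ in the brake case. At the regular points with $s\neq\pm1$, the second fundamental form of $B'$ is injective on symmetric $2$-tensors.
\item[(B.3)] At $s=1$, the vectors $\dot\gamma,\ddot\gamma,\Psi_s',\Psi_{ts}',(\cL\Psi_s)'$ are linearly independent wherever $\gamma$ is curved.
\item[(B.4)] For each $s$, a space of fields along $\Psi(\cdot,s)$ which are tangent to $B'$, and on which the second variation for $\tU$ is non-positive, has dimension at most $16$.
\end{enumerate}
\end{Lemma}

We call $B$ a \emph{band}, the loops $\Psi(\cdot,s)$ its \emph{leaves}, and $\Psi(\cdot,0)$ its \emph{core}.

\begin{proof}
Write $E(s)=E[X(\cdot,s)]$. By the definition of $E$, the function $\frac12\alpha_s-(X_{tt}+\nabla U(X))\cdot X_s$ has mean zero. Let $\beta$ be its $t$-primitive of mean zero. By (G.4), $\beta/\chi^2$ is smooth. We shall find $u$ such that
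\begin{equation}\label{metric}
|u_t|^2=\alpha/\chi^2,\qquad u_t\cdot u_s=\beta/\chi^2 .
\end{equation}
Then $|\Psi_t|^2=2(E-U(\Psi))$ and $\partial_t(\Psi_t\cdot\Psi_s)=\partial_s(E-2U(\Psi))$. Therefore
\begin{equation}\label{tangential}
-\Psi_{tt}\cdot d\Psi=d\bigl(U(\Psi)\bigr).
\end{equation}

For a rotation, let $\varpi(t,s)\in\bR^3$ be an embedding of the M\"obius band $(t,s)\sim(t+\pi,-s)$. For a brake orbit put $c=\cos t$ and $\varpi=(c^2,cs,s^2)$. We need a Riemannian metric $G$ on $\bR^3$ such that the $tt$- and $ts$-coefficients of $\varpi^*G$ are given by \eqref{metric}. This condition is convex, so it is enough to satisfy it locally. Away from $c=s=0$, use (G.3) and take the $ss$-coefficient large. Near $c=s=0$, by parity, the prescribed $cc$- and $cs$-coefficients have the form $a_1c^2+a_2s^2$ and $a_3cs$. Here the $a_i$ are smooth functions of $(c^2,s^2)$ and $a_1,a_2>0$. Take $G_{11}=a_1/4$, $G_{22}=a_2$, $G_{13}=(a_3-a_2)/4$, $G_{12}=G_{23}=0$ and $G_{33}$ large. Finally add $\Lambda\,d(s^2)^2$ to $G$, where $\Lambda$ is a large constant.

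Nash's theorem \cite[Theorem 2]{N} says that a closed Riemannian $3$-manifold has a smooth isometric embedding into any ball of $\bR^{30}$. Let $\nu:\bR^3\to\bR^9$ be a small multiple of the map given by the monomials of degrees $1$ and $2$. Extend $G-|d\nu|^2$ from a neighborhood of the image of $\varpi$ to a metric on $S^3$, and let $N$ be a Nash embedding for it. Then $u=(\nu,N)\circ\varpi$, read in flat coordinates on $\Sigma$ centered at $u_0$, solves \eqref{metric}.

Because of $\nu$, the components tangent to $\Sigma$ of the first and second derivatives of $u$ along the surface are linearly independent. Moreover, $u$ and $Du$ are normal to $\Sigma$. Looking at the component $w=\chi u$, we obtain (B.2) and (B.3).

By \eqref{tangential}, the values $U(\Psi)$ and the gradients $-\Psi_{tt}$ form a $1$-jet along the regular part of $B'$, which extends locally to a function $\tU$. Near the cone point, $B'$ is the image of the cone $y_1y_3=y_2^2$ under an embedding of a ball of $\bR^3$. Even smooth functions of $(c,s)$ are smooth functions of $y=\varpi$, see \cite{Sch}. After subtracting an extension of the values, we have to realize a covector $\sum f_i\,dy_i$ with $2cf_1+sf_2=cf_2+2sf_3=0$. These equations give $(f_1,f_2,f_3)=(s^2,-2cs,c^2)f_0$ with $f_0$ smooth and even. So the covector is the differential of $(y_1y_3-y_2^2)f_0$ along the cone. Derivatives normal to the embedded ball can be prescribed freely. A partition of unity gives (B.1).

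For (B.4), let $\xi=a\Psi_t+b\Psi'_s$ vanish near $\frac\pi2\bZ$. Both $\Psi_t$ and $\Psi_s'$ are Jacobi fields of $\tU$, and their Wronskian is $dE/ds$. Integration by parts gives
\[
\cI(\xi)=\int\Bigl(|\dot a\Psi_t+\dot b\Psi_s'|^2+2\frac{dE}{ds}\,\dot ab\Bigr)dt .
\]
By (G.1)--(G.3) and parity, there is $C$ independent of $\Lambda$ such that
\[
|\sin2t|\leq C|\Psi_t|,\qquad |dE/ds|\leq C|\chi s|,\qquad |\Psi_t\cdot\Psi_s|\leq C|\chi s||\Psi_t| .
\]
Also $|\Psi_s'|^2\geq4\Lambda\chi^2s^2$. So for large $\Lambda$ the first term of the integrand is at least $\frac12|\Psi_t|^2\dot a^2+\Lambda\chi^2s^2\dot b^2$. Hardy's inequality $\int b^2/\sin^22t\leq C\int\dot b^2$ then gives $\cI(\xi)\geq\frac12\int|\dot a\Psi_t+\dot b\Psi'_s|^2$. By approximation, a tangent field which vanishes on $\frac\pi2\bZ$ and has $\cI\leq0$ has constant $a,b$ on each of the four complementary intervals. Such fields form a space of dimension at most $8$, and vanishing on $\frac\pi2\bZ$ imposes at most $8$ conditions.
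\end{proof}

\begin{Remark}\label{avoid}
If a thin set misses $\gamma$, then after a generic small change of $u_0$ it misses the guide, and hence the band. Also $|\Psi|=|X|$, so
\begin{equation}\label{virial}
-\Psi_{tt}\cdot\Psi=2\bigl(E-U(X)\bigr)-\tfrac12\partial_t^2|X|^2 .
\end{equation}
\end{Remark}

We now use the freedom in the normal Hessian.

\begin{Lemma}\label{gap}
\begin{enumerate}
\item[(a)] Let $k>16$. One can choose $\tU$ so that along every leaf the second variation on horizontal fields has index $k$, and its kernel consists of combinations of $\Psi_t$ and $\Psi'_s$. In the brake case one can also arrange that the core has no non-zero odd Jacobi field with $\xi(t+\pi)=-\xi(t)$.
\item[(b)] Consider the potentials $U_1$ defined near $\gamma$ such that on $B$ we have $U_1=U$ and $\nabla U_1-\nabla\tU=\rho\,(\nabla U-\nabla\tU)$, with $\rho$ smooth and positive. Suppose that $\gamma$ is non-degenerate for one of them, with the same index as for $U$. Then this potential is joined to $U$ by a smooth path of such potentials along which $\gamma$ stays non-degenerate.
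\end{enumerate}
\end{Lemma}

\begin{proof}
In both cases we have a one-parameter family of forms $\cI_\tau$, given by the leaves in (a) and by linear interpolation in (b). We factor out the kernel which is always present, namely the span of $\Psi_t,\Psi'_s$ in (a) and of $\dot\gamma$ in (b). We may add to the potential any function whose $1$-jet vanishes on $B'$, respectively on $B$. This subtracts from $\cI_\tau$ the integral of an arbitrary quadratic form in the normal component $\xi^\perp$. Let $\Pi\geq0$ be such a term, definite on the normal spaces at all regular points. In (b), let $k$ be the index of $\gamma$.

Fix a short interval $J$, disjoint from $\frac\pi2\bZ$, on which $\gamma$ is curved. Substitute a tangent field $a\Psi_t+b\Psi_s$, or its projection, into the Jacobi equation. By (B.2) and (B.3), a Jacobi field which is tangent on a subinterval of $J$ belongs to the span just described. Here we use that in (b) the operator sends $\Psi_s$ to a positive multiple of $\cL\Psi_s$. This has two consequences.

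First, $\Pi$ is definite on the kernel of $\cI_\tau-c\Pi$. The $j$-th eigenvalue of this form is negative for large $c$. For $j>16$ it is positive as $c\to-\infty$, since otherwise weak limits of eigenfunctions would contradict (B.4). So it vanishes for exactly one value $c_j(\tau)$, which depends continuously on $\tau$.

Second, if $\xi_1,\xi_2$ are independent elements of the kernel, then the three symmetric products of $\xi_1^\perp,\xi_2^\perp$ are linearly independent on $J$. Indeed, a relation would force some real combination of $\xi_1^\perp,\xi_2^\perp$ to vanish on a subinterval. Hence a kernel of any given dimension $\geq2$ is a condition of codimension at least $3$ with respect to perturbations supported on $J$. Generically it does not occur in the two-parameter family indexed by $(\tau,c)$. Then $c_k<c_{k+1}$, and we subtract $c(\tau)\Pi$ with $c_k<c(\tau)<c_{k+1}$. No change is needed near an end of the parameter interval at which the conclusion already holds. This proves (b).

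In (a) we treat the core first, with $\pi$-periodic perturbations. There $\xi_1,\xi_2$ can be chosen $\pi$-periodic or antiperiodic. Their two squares give codimension $2$, which is enough for the single parameter $c$. In the brake case, a generic $c\in(c_k,c_{k+1})$ also excludes odd antiperiodic Jacobi fields. The conclusion persists for $|s|\leq s_0$. We apply the general argument for $s\geq s_0$ and extend by symmetry.
\end{proof}

\subsection{Removal of a primitive orbit}

\begin{Proposition}\label{removal}
Let $B$ be a band for $\gamma$, and let $\cW$ be a bounded neighborhood of $B$ whose closure meets no other orbit. Assume that
\begin{enumerate}
\item[(A)] for each $C$, the orbits meeting $\overline\cW$ of all potentials $U+W$, with $W$ supported in $\cW$ and $\|W\|_{C^1}\leq C$, are uniformly bounded.
\end{enumerate}
Then for every $\ve>0$ there is a potential $U^*$, equal to $U$ outside a compact subset of $\cW$, such that $|U^*-U|<\ve$ and
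\begin{enumerate}
\item the only orbits of $U^*$ meeting $\cW$ are two non-constant, non-degenerate, $\pi$-periodic orbits,
\item each $q\in\operatorname{supp}(U^*-U)$ is within $\ve$ of a point $\Psi(t,s)$ such that $\nabla U^*(q)$ is within $\ve$ of the segment joining $\nabla U(\Psi(t,s))$ and $-\Psi_{tt}(t,s)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We make five modifications, all supported very close to $B$. The fourth is $C^0$-small and satisfies (2). The others are arbitrarily $C^1$-small. So (A) bounds all the orbits below, together with their velocities, from the outset. Under $C^1$-small modifications, orbits meeting $\overline\cW$ converge to orbits of the preceding potential.

Choose $\tU$ by Lemma \ref{gap}(a), with $k+1$ equal to the index of $\gamma$. The loops
\begin{equation}\label{family}
\Psi(\cdot,s)+\zeta e_z
\end{equation}
then form a non-degenerate manifold of orbits of $\tU$.

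\emph{Step 1: a saddle at $\gamma$.} On $B$ the vector $f=\nabla U-\nabla\tU$ is normal to $B$. It vanishes on $\gamma$, where $f_z=\partial_zU$ has a simple zero, so $f/f_z$ is smooth. Hence near $\gamma$ there is a function $h$ of the horizontal coordinates such that $\zeta=z-h$ satisfies $\zeta=0$ and $\nabla\zeta=f/f_z$ on $B$. Near $\gamma$, the functions $h,\zeta$ are constant on the loops \eqref{family} and parametrize them. On the rest of $B$ we put $h=z$.

For small $\theta>0$, the orbit $\gamma$ is non-degenerate of index $k+1$ for the potential $\tU+\theta h\zeta$. By Lemmas \ref{gap}(b) and \ref{log}, we may assume that $U=\tU+\theta h\zeta$ near $\gamma$. No new orbit has appeared, $U=\tU$ on $B$, and $\partial_zU>0$ on $B\cap\{h>0\}$.

\emph{Step 2: flattening the saddle.} Let $\varphi$ be non-decreasing, zero exactly on $[0,1]$, and equal to $1$ on $[2,\infty)$. For small $\eta>0$ put
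\[
F(h,\zeta)=\theta h\zeta\,\varphi\bigl((h^2+\zeta^2)/\eta^2\bigr).
\]
The function $F$ vanishes on the disc $\Delta=\{h^2+\zeta^2\leq\eta^2\}$. Outside $\Delta$, the derivative $F_h$ has the sign of $\zeta$, and $F_\zeta$ has the sign of $h$. Using a cut-off independent of $\eta$, replace $\theta h\zeta$ by $F$ near $\gamma$. The $C^2$-norm of $F$ is $O(\theta)$, uniformly in $\eta$. By Lemma \ref{slow}, the orbits meeting $\overline\cW$ are now the loops \eqref{family} with $(h,\zeta)\in\Delta$. Let $\cN_0$ be their union.

\emph{Step 3: excluding returns to the band.} We shall use the following consequence of (B.2).
\begin{enumerate}
\item[($*$)] A horizontal trajectory of $\tU$ which has second order contact with $B'$ at a regular point with $s\neq\pm1$ is the projection of a leaf.
\end{enumerate}
Indeed, the second fundamental form takes the same value on its velocity as on $\Psi_t$, so the velocity is $\pm\Psi_t$.

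Let $\cN$ be a compact neighborhood of $\cN_0$, and put $\cF=\cN\cup(B\cap\{h\geq0\})$. If $\cN$ is small, then no solution which obeys our velocity bound goes from $\{h\leq0\}$ to $\{h\geq\eta/2\}$ inside $\cF$ in time at most $2\pi$. Otherwise, in the limit, a trajectory of $\tU$ would do so inside $\cN_0$, contradicting ($*$).

Apply Lemma \ref{generic}(b), taking for $\cO$ a small neighborhood of $\cF$ with $\cF$ removed. For $\cZ$ take the set of vectors tangent to $B$, including the three-dimensional tangent space at the cone point. This creates no orbits. From now on, every arc of a solution which starts and ends tangent to $B\cap\{h\geq\eta\}$ stays in $\cF$.

\emph{Step 4: supplying the normal force.} Since $\partial_zU>0$ on $B\cap\{h>\eta\}$, the equation $U(x,h,w)=\tU(x,w)$ extends $h$, and with it $\zeta=z-h$, from $\cN$ to a neighborhood of $\cF$. On $B$ we have $\nabla U-\nabla\tU=\partial_zU\,\nabla\zeta$.

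Choose horizontal cut-offs $\omega_j$ with values in $[0,1]$, equal to $1$ near $B'\cap\{h\geq\eta/2\}$ and with supports shrinking to this set. Then choose odd functions $\psi_j$ with supports shrinking to $0$ such that
\[
\psi_j(\zeta)=\zeta\ \text{ for }|\zeta|\leq\ve_j,\qquad -1/j\leq\psi_j'<1\ \text{ for }|\zeta|>\ve_j,\qquad \|\psi_j\|_\infty\|\nabla\omega_j\|_\infty\to0 .
\]
Put $U_j(q)=U(q-\omega_j\psi_j(\zeta)e_z)$. The support of $U_j-U$ shrinks to $B_\eta=B\cap\{h\geq\eta\}$, and
\begin{equation}\label{force}
\nabla U_j=\nabla U-\omega_j\psi_j'\,(\nabla U-\nabla\tU)+o(1).
\end{equation}
This gives (2). We claim that for large $j$ every orbit of $U_j$ meeting $\overline\cW$ is one of the loops \eqref{family}.

Let $q_j$ be such orbits, converging in $C^1$ to a loop $q$. Outside $B_\eta$ this loop solves the equation for $U$. If it meets $B_\eta$ at finitely many times, then it is an orbit of $U$. So it is one of the loops of Step 2 and misses $B_\eta$. Then $q_j$ is also an orbit of $U$, and the claim holds.

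Otherwise, let $Z$ be the set of accumulation points of $q^{-1}(B_\eta)$. At times in $Z$ the loop is tangent to $B$, and between them it solves the equation for $U$. By Step 3 it stays in $\cF\cap\{h>0\}$. By \eqref{force}, almost everywhere on $q^{-1}(B)$ we have $\ddot q=-\nabla\tU-\vartheta\nabla\zeta$ with $\vartheta\geq0$. At the other times $\ddot z=-F_\zeta\leq0$. Thus $\ddot z\leq0$ almost everywhere, and periodicity forces equality. It follows that $q$ is an orbit of $\tU$ with constant $z$. At times in $Z$ it has second order contact with $B$. Near the cone point, where $\nabla\tU\neq0$, it even moves inside $B$. By ($*$), $q$ is a leaf with $h\geq\eta$.

In a fixed neighborhood of this leaf,
\[
\partial_zU_j=(1-\omega_j\psi_j')\,\partial_zU(q-\omega_j\psi_je_z)\geq0,
\]
and $\nabla U_j=\nabla\tU$ wherever equality holds. Since $\int\partial_zU_j(q_j)\,dt=0$, the loop $q_j$ is an orbit of $\tU$. So it belongs to the family \eqref{family}. In the brake case one more possibility arises, namely that $q$ is the core shifted by $\pi/2$. Then $q_j$ is $\pi$-periodic by the last statement of Lemma \ref{gap}(a). So its shift by $\pi/2$ is even as well, and the same conclusion follows. This proves the claim. Fix a large $j$.

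\emph{Step 5: destroying the leaves.} Let $g$ be a smooth horizontal function which equals $\ve_j^2(1+s^2)/10$ on $B$ and is a function of $h$ near $\cN_0$. There $dg/dh<0$. Put $P=\zeta^3-3g\zeta$, and let $U^*=U_j+\lambda P$, with $P$ cut off away from the orbits found in Step 4. As $\lambda\to0^+$, orbits of $U^*$ converge to those orbits. There are three possibilities for the limit.

If $h\leq\eta$, then near the limit $U_j=\tU+F_j(h,\zeta)$. Here $F_j=F$ for $h\leq3\eta/4$ and $F_j=F(h,\zeta-\psi_j(\zeta))$ for $h\geq\eta/2$. This function is flat at the limit, so Lemma \ref{slow} applies. But $\partial_h(F_j+\lambda P)\neq0$ for $\zeta\neq0$, and $\partial_\zeta(F_j+\lambda P)<0$ for $\zeta=0$. So there are no orbits nearby.

If $h>\eta$ and $|\zeta|=\ve_j$, then $\partial_zU^*>0$ nearby, and again there are no orbits.

If $h>\eta$ and $|\zeta|<\ve_j$, then $U^*=\tU+\lambda P$ nearby. The only critical points of $P(s,\zeta)$ are $(0,\pm\ve_j/\sqrt{10})$, and they are non-degenerate. The Liapunov--Schmidt reduction gives exactly two orbits, both non-degenerate. By uniqueness they are invariant under the shift by $\pi$. The shifted core is treated as in Step 4.
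\end{proof}

\subsection{From low to high frequencies}

Consider the potential
\begin{equation}\label{model}
v(q_1)+\tfrac12\sum_{j\geq2}\omega_j^2q_j^2,\qquad \omega_j\geq\tfrac34,\quad\omega_j\notin\bZ .
\end{equation}
Here $v$ is even and equals $\frac9{32}q_1^2$ near $0$, while $v''$ is non-decreasing in $|q_1|$ and equals $\Omega^2$ for large $|q_1|$, with $\Omega>1$, $\Omega\notin\bZ$. The half-period $\tau(E)$ of the $q_1$-oscillation satisfies
\begin{equation}\label{period}
2E\,\frac{d\tau}{dE}=\int_0^\tau\frac{v'^2-2vv''}{v'^2}\,dt,\qquad (v'^2-2vv'')'=-2vv''' .
\end{equation}
So beyond the harmonic range it has a negative derivative, and it decreases from $4\pi/3$ to $\pi/\Omega$. Hence \eqref{model} has finitely many orbits, all non-degenerate. Exactly one of them is primitive, and it is a brake orbit.

\begin{Lemma}\label{brake}
There is $\Omega_0>1$ such that for $\Omega\geq\Omega_0$ this brake orbit has a guide in $\bR^{125}$. This remains true after a sufficiently $C^\infty$-small, compactly supported perturbation in the variables $q_1,\ldots,q_5$.
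\end{Lemma}

\begin{proof}
Take $z=q_8$ and $w=(q_9,\ldots,q_{125})$. We construct the loops for $s$ decreasing from $1$ to $0$, in three stages.

Let $N>\omega_6,\omega_7$ be an integer, and put $\xi=e_z+u_0+\lambda_1\cos(Nt)e_6+\lambda_2\cos((N+1)t)e_7$. For suitable $\lambda_1,\lambda_2$, the function $\xi\cdot\cL\xi$ is a positive multiple of $\sin^2Nt+\sin^2(N+1)t$. Lemma \ref{tip} and the implicit function theorem give loops for $s$ near $1$ which satisfy (G.4) and have $\alpha=0$ at $t=0,\pi$. They satisfy (G.3). We stop at a small value of $1-s>0$ and keep $z,w$ constant from then on.

Call a pair $(c,E)$, where $c$ is an even loop, \emph{feasible} if $(E-U(c))/\sin^2t$ is smooth and positive and there is a smooth even function $\rho$ with
\[
\rho>\rho_0:=\frac{|\dot c|}{\sqrt{2(E-U(c))}},\qquad \overline\rho=1,\qquad \overline{\rho\,U(c)}=\frac{E-A}2 .
\]
In the new time $\int\rho\,dt$ such a loop has $E[c]=E$ and $\alpha/\sin^2t>0$. Feasibility is stable under small perturbations which keep the end points on $\{U=E\}$, and the conditions on $\rho$ are convex. So it suffices to find a path of feasible pairs.

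In the second stage we extend the arc of the last loop to a curve close to the $q_1$-axis, and raise $E$, using the part of the curve where $U\leq E$. Let $\tau(E)$ be the half-period of the motion constrained to the curve. Put $\delta(E)=\pi(A+E)-\int\sqrt{2(E-U)}\,|dq|$, so that $\delta'=\pi-\tau$. Considering $\rho-\rho_0$, we see that feasibility means
\[
0<\delta<2(E-\min U)\,\delta',
\]
the minimum being taken over the curve. By \eqref{period}, $\delta''>0$ on any fixed bounded range of energies, if the perturbation and $1-s$ are small. Hence both inequalities persist as $E$ increases.

In the third stage $E$ is large and fixed. Rescale the plane $(q_1,q_2)$ linearly so that $U/E$ tends to $|c|^2$ as $E\to\infty$. If we then let $\Omega\to\infty$, the conditions become
\[
\rho>\frac{|\dot c_2|}{\omega_2\sqrt{1-|c|^2}},\qquad \overline\rho=1,\qquad\overline{\rho|c|^2}=\frac12 .
\]
Let $Y$ be an even periodic function which vanishes on $[0,\pi/2]$ and then increases to a non-degenerate maximum $Y(\pi)=1$. Put
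\[
c_\vartheta(t)=Y(\pi-t)e_1+Y(t)(\cos\vartheta\,e_1+\sin\vartheta\,e_2).
\]
Deform $\cos t\,e_1$ linearly to $c_\pi$, decrease $\vartheta$ to $0$, deform $c_0$ linearly to $(1-2(1-s^2)\sin^2t)e_1$ with a small $s>0$, and finally let $s\to0$. All these loops pass through $0$. For all of them the lower bound for $\rho$ has mean at most $1/(2\omega_2)\le 2/3$, and if it is non-zero, the average of $|c|^2$ with this weight is $1/2$. So a suitable $\rho$ exists. By compactness this remains true for large $\Omega$ and then large $E$, after a small adjustment of the turning points. The last loops are $\pi$-periodic, and for them $E-U$ is comparable to $\sin^2t(\cos^2t+s^2)$. There we take $\rho$ to be $\pi$-periodic and even in $s$. This gives (G.1) and (G.3) at the core.
\end{proof}

Suppose that a potential $U$ equals a quadratic form $Q$ near $0$, and that $G=Q$ outside a compact set. To \emph{insert} $G$ into $U$ means to pass to $U+\lambda^2(G-Q)(q/\lambda)$ with small $\lambda>0$. The added term is bounded in $C^2$. As $\lambda\to0$, orbits which converge to $0$ are rescaled orbits of $G$, and Lemma \ref{persist} applies to those which converge to a non-constant, non-degenerate, non-primitive orbit.

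\begin{Proposition}\label{low}
Let $n\geq250$ and $Q=\frac12\sum\Omega_j^2q_j^2$, where $\Omega_j\geq\Omega_0$ and $\Omega_j\notin\bZ$. There is a potential $G$ which equals $\frac9{32}|q|^2$ near $0$ and $Q$ outside a compact set, is positive and without critical points on $\bR^n\setminus\{0\}$, and has only non-degenerate, non-primitive orbits.
\end{Proposition}

\begin{proof}
By repeated insertion, it is enough to raise one frequency from $\frac34$ to $\Omega\geq\Omega_0$ while the others stay fixed. Let $Q^-$ and $Q^+$ be the two quadratic forms. We start from \eqref{model}. All the potentials below differ from $Q^+$ by functions with bounded gradient. Since $Q^+$ has no integer frequency, their orbits are bounded in terms of that bound. In particular (A) holds.

First we work in $\bR^{125}$. Apply Lemma \ref{generic} in a large punctured disc of the plane $(q_1,q_2)$; its proof allows the perturbation to be small in any $C^k$. Then apply Lemma \ref{push} with $y=(q_3,q_4,q_5)$. The primitive brake orbit becomes embedded and disjoint from the other orbits. Remove it in the even setting, using Lemmas \ref{brake}, \ref{band} and Proposition \ref{removal}. Now all even orbits are non-primitive and non-degenerate in the even setting. Primitive rotations may have appeared.

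Apply Lemma \ref{generic} in a large punctured ball of $\bR^{125}$. Then there are finitely many orbits, all non-degenerate. By Lemma \ref{persist} the primitive ones $\gamma_1,\ldots,\gamma_m$ are rotations. Add the remaining harmonic oscillators. Using three of them and Lemma \ref{push}, make each $\gamma_l$ embedded and disjoint from all other orbits. Take $118$ further coordinates as $(z,w)$, and put
\[
X=\lambda(s)\gamma_l+\chi(s)(le_z+u_0),\qquad s\geq0 .
\]
As $s$ decreases from $1$, first let $\chi$ grow from $0$ to a large value with $\lambda=1$, and then let $\lambda$ decrease to $0$. Keep both constant near $s=0$. For some $b>0$ we have $\alpha=b\chi^2$ in the first part and $\alpha=b\chi^2+O(1)$ in the second. So these families are guides. They are pairwise disjoint and miss all other orbits. Proposition \ref{removal} removes all the $\gamma_l$.

Finally, cut off the difference from $Q^+$ outside a very large ball. By the a priori bound this does not affect the orbits. Cut off the difference from $Q^-$, which is flat at $0$, in a very small ball, and use Lemma \ref{persist}. No step has created a constant orbit, and all modifications can be taken small enough to preserve positivity.
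\end{proof}

\subsection{The potential at infinity}

Fix a half-integer $\Omega\geq\Omega_0$. With $r=|q|$, put
\[
\Phi=\tfrac13\bigl((r^2+\Omega^4)^{3/2}-\Omega^6\bigr),\qquad U_0=\Phi+\frac\kappa2\sum_jjq_j^2+\sum_{i<j}p_{ij}(q_i,q_j).
\]
Here $p_{ij}$ vanishes outside $\cO_{ij}=\{|q_i|>r_1,\ |q_j|>r_1\}$ and $\|p_{ij}\|_{C^2}\leq\kappa/4n$. The equations of motion have the form
\begin{equation}\label{hill}
\ddot q_j+(a+b_j)q_j=0,\qquad a=(r^2+\Omega^4)^{1/2},\quad |b_j|\leq2n\kappa,\quad b_{j+1}-b_j\geq\kappa/2 .
\end{equation}
For an orbit put $R=\max r$ and $L=q\wedge\dot q$.

\begin{Lemma}\label{infinity}
There are positive $c_0$, $\kappa\ll c_0^2$ and $r_1$ such that the following holds for all such $p_{ij}$.
\begin{enumerate}
\item[(a)] Every non-constant orbit of $U_0$ is of one of two kinds. Either it lies on a coordinate axis and is non-degenerate and non-primitive, or it is a rotation in a coordinate plane $(q_i,q_j)$ with $|L|\geq c_0R^2/2$. In the second case it has non-zero curvature, meets $\cO_{ij}$, and has no periodic Jacobi field normal to the plane. Moreover, $\min r\geq2r_1$ and $\min r\gtrsim R^{1/2}$.
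\item[(b)] Let $W$ range over a $C^1$-bounded set of functions supported in a fixed ball. As $R\to\infty$, the orbits of $U_0+W$ meeting this ball lie within $O(1/R)$ of a coordinate axis.
\item[(c)] If the functions $W$ are bounded in $C^2$, these orbits are non-primitive for large $R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\Omega\notin\bZ$, the number $R$ is bounded below on the non-constant orbits of $U_0$. The identity $\overline{|\dot q|^2}=\overline{q\cdot\nabla U}$ gives $|\dot q|\lesssim R^{3/2}$ and $\overline{r^2}\gtrsim R^2$. Unless indicated, constants depend only on $n$ and $\Omega$.

\emph{Small angular momentum.} Let $q$ be an orbit of $U_0+W$ with $|L|\leq c_0R^2$ and $\|\nabla W(q)\|_{L^1}\leq\kappa^2R$. Choose $i$ with $\max|q_i|\geq R/\sqrt n$. We claim that every periodic solution of $\ddot\xi+(a+b_j)\xi=f$, $j\neq i$, satisfies
\begin{equation}\label{linear}
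N:=\|\xi\|_\infty+R^{-1/2}\|\dot\xi\|_\infty\leq\kappa^{-2}\|f\|_{L^1}.
\end{equation}
Suppose not. Put $g=2\Phi/r^2$, so that $r^2/R\lesssim a-g\leq r$, and let
\[
J=q_i\dot\xi-\dot q_i\xi,\qquad K=\dot q_i\dot\xi+gq_i\xi,\qquad K_0=\dot q_i^2+gq_i^2 .
\]
With errors measured in $L^1$,
\begin{align*}
\dot J&=(b_i-b_j)q_i\xi+O(\kappa^2RN),\\
\dot K&=(g-a)\bigl(J+2\xi(\dot q_i-q_i\dot r/r)\bigr)+O(\kappa R^{3/2}N).
\end{align*}
Here $|\dot q_i-q_i\dot r/r|\leq|L|/r$. The first equation shows that $J$ oscillates by $O(\kappa RN)$. Integrating the second over the period gives $J=O(c_0RN)$. Therefore $K$ oscillates by $O(c_0R^2N)$. In the same way $K_0$ oscillates by $O(c_0R^3)$. Hence $K_0\gtrsim R^3$, and then $\overline{q_i^2}\gtrsim R^2$. The identities
\[
K_0\xi=Kq_i-J\dot q_i,\qquad K_0\dot\xi=K\dot q_i+gJq_i
\]
give $\xi=\lambda q_i+O(c_0N)$ and $\dot\xi=\lambda\dot q_i+O(c_0R^{1/2}N)$ for a constant $\lambda$. For small $c_0$ it follows that $|\lambda|R\gtrsim N$. Thus $|\int(b_i-b_j)q_i\xi\,dt|\gtrsim\kappa RN$, which contradicts $\int\dot J\,dt=0$. This proves \eqref{linear}.

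(a) If $|L|\leq c_0R^2$, then \eqref{linear} shows that the orbit lies on an axis and has no normal periodic Jacobi field. It is non-degenerate by \eqref{period}, and its minimal period is less than $2\pi/\Omega$.

Otherwise $|L|\geq c_0R^2/2$ at all times, because $|\dot L|\lesssim\kappa R^2$. Then $r\geq|L|/|\dot q|\gtrsim c_0R^{1/2}$, which determines our choice of $r_1$. Also $\dot q\wedge\ddot q=aL+O(\kappa r|\dot q|)\neq0$. For a solution $\xi\ne0$ of any of the linear equations \eqref{hill}, let $\phi$ be the polar angle of the vector $((r\dot\xi-\dot r\xi)/|L|,\ \xi/r)$. Differentiating, we find $\dot\phi=|L|/r^2+O(\kappa/c_0)$. So all non-zero periodic solutions of all $n$ equations have the same number of zeros. For a Hill operator at most two periodic eigenvalues, with fixed ordinal numbers, have eigenfunctions with a given number of zeros \cite{MW}. The eigenvalues depend strictly monotonically on the coefficient. Hence at most two of the equations have non-zero periodic solutions. So the orbit lies in a coordinate plane and has no normal periodic Jacobi field. It winds around $0$, and therefore meets $\cO_{ij}$.

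(b) For large $R$ we have $|L|\leq O(R^{3/2})+C\kappa R^2\leq c_0R^2$. The orbit passes through the ball $O(R^{1/2})$ times, and each passage takes time $O(R^{-3/2})$. So $\|\nabla W(q)\|_{L^1}=O(1/R)$. Apply \eqref{linear} to $\xi=q_j$.

(c) Rescale space by $R$ and time by $R^{-1/2}$. The orbit then follows the oscillation of amplitude $1$ of the potential $|q|^3/3$ along the $q_i$-axis. Its transversal coordinates and velocities are $O(R^{-2})$. Let $\mathcal P$ be the return map to the section $\{q_i=\frac12,\ \dot q_i>0\}$ in its energy level. Over one oscillation, the gradient and the Hessian of the rescaled potential differ from those of $|q|^3/3$ by $O(\kappa/R)+o(1/R)$ in $L^1$. The latter Hessian is Lipschitz. So on a ball which contains all the return points, $d\mathcal P=M+O(\kappa/R)$ for large $R$, where $M$ is the transversal monodromy of the limiting oscillation.

By rotational symmetry $(M-\mathrm{Id})^2=0$. Hence in a suitably weighted norm $\|d\mathcal P-\mathrm{Id}\|\lesssim(\kappa/R)^{1/2}$. In one period the orbit returns $k$ times, where $2\leq k\lesssim R^{1/2}$. Since $\kappa$ is small, each displacement $\mathcal P^{l+1}y-\mathcal P^ly$, $0\le l<k$, differs from $\mathcal Py-y$ by at most $\frac12\|\mathcal Py-y\|$. The displacements sum to zero, so $\mathcal Py=y$.
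\end{proof}

\begin{Lemma}\label{rosette}
Every primitive orbit $\gamma$ of $U_0$ admits a family $X$ satisfying {\rm(S)}, {\rm(G.1)--(G.3)}, $\xi\cdot\cL\xi>0$ and $|X|\geq\min|\gamma|$. If $R$ is large, the right side of \eqref{virial} is at least $2.03\,U_0(X)$.
\end{Lemma}

\begin{proof}
Choose $z,w$ among the coordinates which vanish on $\gamma$. Let $e$ be the unit vector in the direction $e_z+\ve u_0$, where $\ve R<r_1$; then (S) will hold. Put
\[
X=\sqrt{1-\theta}\,\gamma+\sqrt{\theta m}\;e,\qquad 0\leq\theta\leq1,
\]
where $m=m(\theta)$ is determined by $\overline{\Phi(X)}=\overline{\Phi(\gamma)}$. The function $m$ is smooth on $[0,1]$, and $\min|\gamma|^2\leq m\leq R^2$. We take $\sqrt\theta=\sin\phi(s)$, where $\phi$ has a simple zero at $s=1$ and equals $\pi/2$ near $s=0$. Since $\Phi$ is convex in $r^2$,
\[
\alpha/2\geq\theta\bigl(E[\gamma]-\Phi|_{r=R}-C\kappa R^2\bigr)\geq\theta\bigl(c_0^2/8-2C\kappa\bigr)R^2 .
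\]
This gives (G.3). The field $\xi$ is a constant multiple of $e$, so $\xi\cdot\cL\xi>0$.

For the last statement write $r=|\gamma|$, rescale so that $\overline{r^3}=1$, and omit errors which tend to $0$ as $R\to\infty$. The potential is then $|q|^3/3$, and $\frac12\partial_t^2r^2=2E-\frac53r^3$. So $E=\frac56$ and $\max r^3\leq\frac52$. By H\"older's inequality,
\begin{equation}\label{holder}
2E-\tfrac12\partial_t^2|X|^2=\tfrac53\bigl((1-\theta)r^3+\theta\bigr)\geq\frac{5\,U_0(X)}{\sqrt{1+\theta(m^3-1)}} .
\end{equation}
Averaging $\partial_t(r^2\dot r)=4Er-\frac73r^4-|L|^2/r$ gives $\overline r\geq0.7\,\overline{r^4}$. Together with $\overline r\,(\overline{r^4})^2\geq1$ this gives $\overline r^{\,3}\geq0.49$. The tangent line inequality for $\Phi$ now yields $m\leq1/\overline r<1.27$. Jensen's inequality yields $(1-\theta)\overline{r^2}+\theta m\leq1$, and $\overline{r^2}\geq1/\max r>0.73$. Hence $\theta(m-0.73)\leq0.27$. For $1\leq m\leq1.27$ we have $m^3-1\leq1.95(m-0.73)$. Therefore $\theta(m^3-1)<0.53$, and the right side of \eqref{holder} exceeds $4.04\,U_0(X)$.
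\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Choose the $p_{ij}$ by applying Lemma \ref{generic} in each coordinate plane. By Lemma \ref{infinity}(a), all orbits of $U_0$ are then non-degenerate. The primitive ones are planar rotations $\gamma_1,\gamma_2,\ldots$, and only finitely many of them meet any compact set. Let $M_l$ be the image of the family given by Lemma \ref{rosette} for $\gamma_l$. These sets are locally finite and miss the ball $\{r\leq r_1\}$.

We first modify $U_0$ inside this ball. Let $Q$ be its quadratic part at $0$. A $C^2$-small change makes $U_0=Q$ near $0$. Insert the potential $G$ of Proposition \ref{low}. Then insert a radial potential with positive radial derivative, which equals $|q|^4$ near $0$ and $\frac9{32}|q|^2$ outside a compact set, and whose Hessian has norm less than $1$. Such a potential is obtained by interpolating slowly in $\log|q|$. By Wirtinger's inequality it has no non-constant orbit. Finally, apply Lemma \ref{generic} in the shell $\{r_1/2<r<r_1\}$.

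The total change is bounded in $C^2$, independently of the scales of insertion. So by Lemmas \ref{infinity}(c) and \ref{persist} we can arrange that all orbits meeting the ball are non-primitive. The resulting potential $U_1$ satisfies (1), has countably many orbits, and has the same primitive orbits as $U_0$.

We continue by induction. Suppose that $U_l$ satisfies (1), equals $U_0$ outside a compact set and near $\bigcup_{k\geq l}M_k$, and has countably many orbits, the primitive ones being the $\gamma_k$ with $k\geq l$. Let $K$ be the union of the coordinate axes, the orbits of $U_l$ other than $\gamma_l$, and the sets $M_k$ with $k>l$. By Lemma \ref{infinity}(b), $K$ is closed, hence thin. The same lemma gives (A) for every bounded set whose closure misses the axes. The set $\gamma_l^{-1}(K)$ is nowhere dense, because $\gamma_l$ is curved and $M_k\setminus\gamma_k$ misses the coordinate planes.

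Apply Lemma \ref{push} to $\gamma_l$, using three coordinates not involved in $M_l$. For a small perturbation no other orbit changes and (S) is preserved. Add the displacement of $\gamma_l$, times a cut-off in $s$, to the family of Lemma \ref{rosette}. Since $\alpha$ still vanishes to second order at $s=1$, conditions (G.1)--(G.3) persist. Lemmas \ref{tip}, \ref{band} and Remark \ref{avoid} give a band close to $M_l$ and disjoint from $K$. Proposition \ref{removal} now gives $U_{l+1}$.

We can take the supports of the successive changes to be locally finite. Hence $U=\lim U_l$ is smooth and satisfies (1). Outside these supports $\nabla U(q)\cdot q/U(q)\to3$ as $|q|\to\infty$. On the supports with large $l$ this ratio is at least $2.01$, by Lemma \ref{rosette}, formula \eqref{virial} and Proposition \ref{removal}(2). This proves (2).

A primitive orbit of $U$ would be an orbit of $U_l$ for all large $l$. It would therefore belong to $\{\gamma_k:k\geq l\}$ for all large $l$, which is impossible. This proves (3).
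\end{proof}

\section{Applications}\label{appl}

At a non-degenerate minimum the minimal periods of small oscillations are governed by the Hessian. For a potential which is quadratic at infinity the same is true of large oscillations. One might expect that every number between these two ranges is a minimal period. Proposition \ref{low} shows that a whole interval can be missing, and that this is a stable phenomenon.

\begin{Theorem}
Let $n\geq250$, and let $\Omega\geq\Omega_0$, $\Omega\notin\bZ$. There are a smooth potential $G$ and an open interval $I\ni2\pi$ such that
\begin{enumerate}
\item $G=\frac9{32}|q|^2$ near $0$, $G=\frac12\Omega^2|q|^2$ outside a compact set, and $0$ is the only critical point of $G$,
\item if $\|U-G\|_{C^2}$ is small, then no solution of \eqref{sys} has its minimal period in $I$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $G$ from Proposition \ref{low}. After rescaling time, $T$-periodic solutions for $U$ are orbits of $(T/2\pi)^2U$. For $T$ near $2\pi$ and $U$ near $G$ they are uniformly bounded, because $\Omega\notin\bZ$. Lemma \ref{persist} shows that they are not primitive.
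\end{proof}

\begin{Remark}
For $G$, small oscillations have minimal period $8\pi/3$, and large circular ones have minimal period $2\pi/\Omega$. The interval $I$ lies between these numbers. A connected family of periodic solutions, such as those obtained by degree theory in \cite{PRS}, can therefore cross $I$ only through multiply covered solutions.
\end{Remark}

\end{document}
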